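\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\Nor}{\mathscr{N}}
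\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\law}{law}

\begin{document}
\title[Quenched large deviations for spin glass dynamics]{Quenched large deviations for symmetric Langevin spin glass dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ diffusions coupled through a symmetric random matrix with independent entries of order $N^{-1/2}$. This class contains the symmetric Langevin spin glass of Ben Arous and Guionnet and the Kuramoto model with random couplings. We prove that, for almost every realization of the couplings, the empirical measure of the trajectories satisfies a full large deviation principle, at every temperature and on every bounded time interval. The rate function is deterministic, and it is the same for all standardized coupling laws with a finite fourth moment. For periodic coefficients, we deduce that the long-time dynamical free energy has a thermodynamic limit.
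\\[8pt]
\textit{2020 Mathematics Subject Classification: 60F10, 60K35, 82C44.}\\
\textit{Keywords: spin glass dynamics, quenched large deviations, planted models, cavity method, universality.}
\end{abstract}
\maketitle

\section{Model and results}

\subsection{Diffusions with frozen symmetric couplings}
Fix $T>0$. For $N\geq1$, we study the system
\begin{equation}\label{eq:sde}
\dd x_{i,t}=b_0(x_{i,t})\,\dd t+\sum_{j=1}^NJ_{ij}\,b(x_{i,t},x_{j,t})\,\dd t+\dd B_{i,t},\qquad i\leq N,\ t\in[0,T],
\end{equation}
with i.i.d.\ initial values and independent Brownian motions $B_i$. The couplings are $J_{ij}=J_{ji}=\omega_{ij}/\sqrt N$ for $i<j$ and $J_{ii}=0$, where $(\omega_{ij})_{i<j}$ is an infinite i.i.d.\ array. The object of interest is the empirical measure
\[
L_N=\frac1N\sum_{i=1}^N\delta_{x_i}
\]
on the path space $\mathcal E=\mathcal C([0,T],\R)$.

\subsubsection{The quenched problem}
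The large deviations of $L_N$ have been studied since the work of Ben Arous and Guionnet \cite{BG95,BG97}, under the law \emph{averaged} over $J$. For frozen couplings, the Borel--Cantelli lemma turns an averaged upper bound into a \emph{quenched} one. This bound need not be sharp, because the averaged system may realize a rare event by changing its couplings. Here we prove matching quenched upper and lower bounds (Theorem~\ref{th:main}).

The main difficulty is the existence of the limit. A quenched probability is the partition function of a spin glass whose spins are trajectories. By Girsanov's formula, its Hamiltonian contains minus the square of the local fields. It is therefore not a Gaussian process, and its free energy is not convex in $J$.

\subsubsection{Strategy}
We take a Gibbs sample along sizes that realize the upper limit of the free energy, and record the statistics of finitely many of its iterated local fields. At any other size, we \emph{plant} a configuration with these statistics. It remains to see that planting hardly changes the law of $J$. If it did, the planted model would have a Thouless--Anderson--Palmer (TAP) state of too large a weight. An iteration would then find this state near the original Gibbs sample, and this would contradict a first moment bound.

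\subsection{Notation and hypotheses}\label{sec:hyp}
\subsubsection{Notation}
The space $\mathcal M(\mathcal X)$ of probability measures on a Polish space $\mathcal X$ carries the bounded Lipschitz distance $d$. The quadratic Wasserstein distance is $d_2$, relative entropy is $\cH(\cdot|\cdot)$, and $I(\cdot\,;\cdot|\cdot)$ is conditional mutual information. We follow \cite{DZ} for the terminology of large deviation principles (LDP). We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for operator norms, $\|\cdot\|_2$ for $L^2$ norms, and $\preceq$ for the order on symmetric matrices. Underlined letters are $N$-tuples. The constant $c$ does not depend on $N$ and may change from line to line. An event holds \emph{with high probability} if its probability tends to one.

Let $\gamma$ be the GOE law on symmetric $N\times N$ matrices, with density proportional to $e^{-N|J|^2/4}$. If $\Psi$ is $a$-Lipschitz for the Frobenius norm, then
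\begin{equation}\label{eq:conc}
\gamma\big(|\Psi-\textstyle\int\Psi\,\dd\gamma|\geq t\big)\leq2e^{-Nt^2/(4a^2)}.
\end{equation}
We also use the entropy inequality
\begin{equation}\label{eq:entineq}
Q(A)\geq\exp\big(-(\cH(P|Q)+\ln2)/P(A)\big).
\end{equation}

\subsubsection{Hypotheses}
\begin{enumerate}
\item[(H1)] The equation $\dd x_t=b_0(x_t)\dd t+\dd B_t$, with the prescribed initial law, has a weak solution on $[0,T]$. Its law is denoted by $\W$.
\item[(H2)] We have $b(x,x')=\sum_{j\geq1}\alpha_ja_j(x)b_j(x')$, where $a_j,b_j$ are measurable and bounded by $1$, $\alpha_j\geq0$, and $\alpha:=\sum_j\alpha_j<\infty$.
\item[(H3)] We have $\E\omega_{12}=0$, $\E\omega_{12}^2=1$ and $\E\omega_{12}^4<\infty$.
\end{enumerate}
By (H2), the interaction drift $D_t\in\R^N$ in \eqref{eq:sde} satisfies $|D_t|\leq\alpha\|J\|\sqrt N$. We let $P_N^J$ be the Girsanov transform of $\W^{\otimes N}$ by this drift. It is the law of a weak solution of \eqref{eq:sde}. By (H3) and \cite{BY}, almost surely $\|J\|\leq3$ for all large $N$.

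\begin{remark}
The hypotheses hold, for every $\beta>0$, in the following models.
\begin{itemize}
\item The symmetric Langevin spin glass \cite{BG97}: $b_0=-U'$, where $U$ confines the spins to a bounded interval, and $b(x,x')=\beta x'$ on this interval.
\item The Kuramoto model with random couplings \cite{Dai}, with noise and identical frequencies: $b_0$ is constant and $b(x,x')=\beta\sin(x'-x)$.
\item Symmetric rate networks: $b_0(x)=-x$ and $b(x,x')=\beta\tanh x'$.
\end{itemize}
\end{remark}

\subsection{Main results}
\begin{theorem}\label{th:main}
Assume \textup{(H1)--(H3)}. There is a good rate function $\mathcal G$ on $\mathcal M(\mathcal E)$ such that, for almost every $(\omega_{ij})$, the laws $P_N^J\circ L_N^{-1}$ satisfy a full LDP with speed $N$ and rate function $\mathcal G$. This function depends only on $\W$ and $b$. In particular, it depends neither on the realization of the couplings nor on their law.
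\end{theorem}

\begin{remark}
Quenched and averaged costs differ in general. Take Gaussian couplings, $b_0=0$, $b=1$ and $x_{i,0}=0$. Let $\lambda$ be the law of $(B_t+t(\xi+1))_{t\leq T}$, with $\xi$ an independent standard Gaussian. Adding $1/N$ to all couplings makes $\lambda$ typical, at an averaged cost of $1/4$. For frozen couplings, the Brownian motions must shift the empirical law of the endpoints by $T$, so Gaussian concentration gives $\mathcal G(\lambda)\geq T/2$.
\end{remark}

The second result concerns time averages, with no restriction on the relative growth of time and size.

\begin{corollary}\label{cor:long}
Assume moreover that $b_0$ is bounded and that $b_0$ and $b$ are $2\pi$-periodic in each variable. Let $L_{N,s}$ be the empirical measure at time $s$ on $\R/2\pi\mathbb Z$, and let $\mathcal V$ be a continuous function on $\mathcal M(\R/2\pi\mathbb Z)$. There is a constant $\Lambda_\infty(\mathcal V)$ such that, almost surely,
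\[
\lim_{N,t\to\infty}\ \sup_{\ul x\in\R^N}\Big|\frac1{Nt}\ln E^J_{\ul x}\exp\Big(N\int_0^t\mathcal V(L_{N,s})\,\dd s\Big)-\Lambda_\infty(\mathcal V)\Big|=0,
\]
where $E^J_{\ul x}$ refers to \eqref{eq:sde} started at $\ul x$.
\end{corollary}

Both statements will be derived from a static one. Let $p$ be the uniform law on a finite set $\mathcal S$, let $f:\mathcal S\to\R^{d_0}$, and let $F$ be continuous on $\mathcal M(\mathcal S)$. Let $\theta(\sigma,\cdot):\R^{d_0}\to\R$ be bounded, with bounded derivatives up to order three. For $\ul\sigma\in\mathcal S^N$, set
\begin{equation}\label{eq:Z}
\Phi_N=F\Big(\frac1N\sum_i\delta_{\sigma_i}\Big)+\frac1N\sum_i\theta\Big(\sigma_i,\sum_jJ_{ij}f(\sigma_j)\Big),\qquad Z_N(J)=\int e^{N\Phi_N}\dd p^{\otimes N}.
\end{equation}

\begin{proposition}\label{prop:static}
The sequence $\phi_N=\frac1N\int\ln Z_N\,\dd\gamma$ converges.
\end{proposition}

\subsection{Earlier work and open questions}
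\subsubsection{Spin glass dynamics}
Averaged large deviation estimates, and the resulting limit dynamics, were obtained in \cite{BG95} for asymmetric couplings and in \cite{BG97} for symmetric ones. See also \cite{Gui}, \cite{Gru} for Glauber dynamics, and \cite{BDG} for the spherical model, which can be diagonalized. Universality of the limit dynamics is studied in \cite{DLZ,DG}, and quantitative propagation of chaos in \cite{AH}. When the disorder sits on the particles, quenched principles follow from conditional versions of Sanov's theorem \cite{Com}. These do not apply to \eqref{eq:sde}, whose Girsanov density is not a function of an empirical measure of independent variables. We know of no earlier full quenched LDP for the model of \cite{BG97}. For the role of dynamical free energies in the physics of glasses, see \cite{JG}.

\subsubsection{Existence of free energies}
The closest results to Proposition~\ref{prop:static} are recent. Ho \cite{Ho} proved that the free energy of non-convex vector spin glasses converges, and Chen, Ho and Issa \cite{CHI} identified the limit. Their Hamiltonians are linear in the disorder. Their proofs rely on a log-concavity argument of Aronow and Lopatto, which uses the convexity of $\ln Z_N$ in the disorder. Formulas for the Ising perceptron and for orthogonally invariant Ising models are given in \cite{OA}; see also \cite{CM}. These results do not cover \eqref{eq:Z}, where vector spins interact nonlinearly with their own local fields.

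\subsubsection{Tools}
Several ingredients of the proof come from the literature. The comparison of planted and uniform disorder goes back to \cite{AC}, and our cavity computation is of the kind used for inference problems in \cite{CKPZ,LM}. The uniform concentration of replicated free energies is an idea of Subag \cite{Sub}. The TAP iteration is a damped form of Bolthausen's \cite{Bol}, and its stability condition is analogous to Plefka's \cite{Ple}. The operator of Section~\ref{sec:local} is an action limit in the spirit of \cite{BS}. The cost that we attach to it is a Gaussian analogue of the entropies of \cite{Bow,BC}.

\subsubsection{Open questions}
We obtain $\mathcal G$ from limits of Laplace functionals, see \eqref{eq:G}, and we do not give a closed formula for it. It would be interesting to find one, and to describe the set on which $\mathcal G$ agrees with the averaged cost.

\subsection{Plan of the paper}
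Section~\ref{sec:red} derives Theorem~\ref{th:main} and Corollary~\ref{cor:long} from Proposition~\ref{prop:static}. Section~\ref{sec:planted} studies planted models. Section~\ref{sec:local} describes the local fields of a Gibbs sample. The two are combined in Section~\ref{sec:conv}, which proves Proposition~\ref{prop:static}.

\section{Reduction to a finite spin system}\label{sec:red}

\subsection{Changing the drift}
\begin{lemma}\label{lem:drift}
For all $c_0,\eta>0$ there is $\delta>0$ with the following property. Let $P,P'$ be Girsanov transforms of $\W^{\otimes N}$ by drifts $D,D'$ with $\int_0^T|D_t|^2\dd t\leq c_0N$ and $\int_0^T|D'_t|^2\dd t\leq c_0N$. Let $F,F'$ be random variables bounded by $c_0$. Suppose that
\[
\int_0^T|D_t-D'_t|^2\dd t+N|F-F'|\leq\Xi:=\sum_i\eps(x_i),
\]
where $\eps:\mathcal E\to[0,c_0]$ and $\W(\eps)\leq\delta$. Then $|\ln E_Pe^{NF}-\ln E_{P'}e^{NF'}|\leq\eta N$.
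\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Write $\dd P/\dd P'=e^{M-\langle M\rangle/2}$, with $\langle M\rangle\leq\Xi$. For $q\geq2$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\ln E_Pe^{NF}\leq\ln E_{P'}e^{NF'}+\frac{2c_0N}q+\frac1q\ln E_{P'}e^{qM+q\Xi}.
\end{equation}
The density of $P'$ with respect to $\W^{\otimes N}$ has second moment at most $e^{c_0N}$, and $e^{2qM-2q^2\langle M\rangle}$ has $P'$-mean one. Two applications of the Cauchy--Schwarz inequality yield
\[
E_{P'}e^{qM+q\Xi}\leq\big(E_{P'}e^{4q^2\Xi}\big)^{1/2}\leq\big(e^{c_0}\,\W(e^{8q^2\eps})\big)^{N/4}.
\]
Take $q$ large and then $\delta$ small. The roles of $P$ and $P'$ are symmetric.
\end{proof}

\subsection{Discretization and truncation}
For a bounded Lipschitz function $F$ on $\mathcal M(\mathcal E)$, let $\Lambda_N(F)=\frac1N\ln E_{P_N^J}e^{NF(L_N)}$.

\begin{proposition}\label{prop:approx}
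For every such $F$ and every $\eta>0$, there is a model of the form \eqref{eq:Z} such that $|\Lambda_N(F)-\frac1N\ln Z_N(J)|\leq\eta$ for all $N$ and all $J$ with $\|J\|\leq3$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
\emph{Step 1: finitely many fields.} Simple adapted processes are dense among bounded progressive ones in $L^2(\W\otimes\dd t)$. So we can find $j_0$, times $0=t_0<\dots<t_{m_0}=T$, and processes $\tilde b_j$ such that
\[
\sum_j\alpha_j\int_0^T|b_j(x_t)-\tilde b_j(t,x)|^2\dd t
\]
has arbitrarily small $\W$-mean. Here $\tilde b_j=0$ for $j>j_0$. For $j\leq j_0$ and $t\in[t_m,t_{m+1})$, $\tilde b_j(t,x)=f_{jm}(x)$ is a function of $x|_{[0,t_m]}$ with finitely many values in $[-1,1]$. Choose also $\pi:\mathcal E\to\mathcal E$ with finite range such that $\W(\|x-\pi x\|_\infty\wedge2)$ is small.

Put $h_{i,jm}=\sum_{i'}J_{ii'}f_{jm}(x_{i'})$. By Lemma~\ref{lem:drift}, at the price of an arbitrarily small error, we may replace $F(L_N)$ by $F(L_N\circ\pi^{-1})$, and the interaction drift of particle $i$ by
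\begin{equation}\label{eq:newdrift}
\sum_{j\leq j_0}\alpha_ja_j(x_{i,t})\,h_{i,jm},\qquad t\in[t_m,t_{m+1}).
\end{equation}

\emph{Step 2: bounded fields.} Let $\chi:\R\to\R$ be smooth, $1$-Lipschitz, constant near $\pm\infty$, and equal to the identity on $[-K,K]$. We want to replace $h$ by $\chi(h)$ in \eqref{eq:newdrift}. Since $h-\chi(h)$ need not be small in Euclidean norm, we first discard the particles that feel a large field. Set $A_0=\{1,\dots,N\}$ and
\[
h^\dagger_{i,jm}=\sum_{i'\in A_m}J_{ii'}f_{jm}(x_{i'}),\qquad A_{m+1}=\Big\{i\in A_m:\max_j|h^\dagger_{i,jm}|\leq K\Big\}.
\]
At most $9j_0m_0N/K^2$ particles lie outside $A_{m_0}$. For large $K$, Lemma~\ref{lem:drift} therefore lets us pass from $h$ to $h^\dagger$, and from $\chi(h^\dagger)$ to $\chi(h)$, with a small error.

It remains to compare the systems with fields $h^\dagger$ and $\chi(h^\dagger)$. Given the past at time $t_m$, the particles move independently on $[t_m,t_{m+1}]$. Those in $A_{m+1}$ have the same transition law in both systems, and this law and $A_{m+1}$ are determined by $(A_m,(x_i|_{[0,t_m]})_{i\in A_m})$. By induction, $(A_{m_0},(x_i)_{i\in A_{m_0}})$ has the same law in both systems. It determines $F(L_N\circ\pi^{-1})$ up to $O(K^{-2})$.

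\emph{Step 3: integrating the paths.} Let $\sigma(x)=(\pi x,(f_{jm}(x))_{j,m})$, and let $\mathcal S$ be the set of its values of positive $\W$-probability. For a deterministic array $h=(h_{jm})$, let $\varrho(x,h)$ be the one-particle Girsanov density of the drift \eqref{eq:newdrift}. The system with fields $\chi(h)$ has density $\prod_i\varrho(x_i,\chi(h_i))$, and the $h_i$ depend only on $(\sigma(x_{i'}))_{i'}$. Conditioning on these labels gives \eqref{eq:Z}, with
\[
\theta(\sigma,h)=\ln\W\big[\mathbf 1_{\{\sigma(x)=\sigma\}}\varrho(x,\chi(h))\big]+\ln\#\mathcal S.
\]
The expectation is a smooth positive function of $\chi(h)$, so $\theta$ has the required regularity.
\end{proof}

\subsection{Proofs of the dynamical results}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Consider a model \eqref{eq:Z}. We have
\begin{equation}\label{eq:lip}
|\ln Z_N(J)-\ln Z_N(J')|\leq cN\|J-J'\|,
\end{equation}
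and the first three derivatives of $\ln Z_N$ in each coupling are bounded uniformly in $N$. Replace the couplings one at a time by Gaussian ones, as in Lindeberg's method \cite{Cha}. This changes $\E\ln Z_N$ by $O(N^2N^{-3/2})$. By \eqref{eq:lip}, adding the GOE diagonal changes it by $o(N)$. When the couplings are revealed one at a time, the martingale increments of $\ln Z_N$ have $L^4$ norm $O(N^{-1/2})$. Burkholder's inequality gives $\E|\ln Z_N-\E\ln Z_N|^4\leq cN^2$. By Proposition~\ref{prop:static} and the Borel--Cantelli lemma, $\frac1N\ln Z_N(J)\to\lim\phi_N$ almost surely.

By Proposition~\ref{prop:approx}, each $\Lambda_N(F)$ thus converges almost surely to a constant $\Lambda(F)$ that does not depend on the law of the couplings. By separability, this holds on a single almost sure event for all the functions $F=-a\,d(\cdot,\lambda)$, with $a\in\mathbb N$ and $\lambda\in\mathcal M(\mathcal E)$. Define
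\begin{equation}\label{eq:G}
\mathcal G(\lambda)=-\inf_{a\in\mathbb N}\Lambda\big(-a\,d(\cdot,\lambda)\big).
\end{equation}
For $r>0$,
\[
e^{-Nar}P^J_N(d(L_N,\lambda)<r)\leq E_{P_N^J}e^{-Na\,d(L_N,\lambda)}\leq P^J_N(d(L_N,\lambda)<r)+e^{-Nar}.
\]
Hence the upper and lower limits of $\frac1N\ln P^J_N(d(L_N,\lambda)<r)$ both tend to $-\mathcal G(\lambda)$ as $r\to0$. This gives the weak LDP \cite[Theorem~4.1.11]{DZ}.

When $\|J\|\leq3$, the Cauchy--Schwarz inequality gives $P_N^J(A)\leq e^{cN}\W^{\otimes N}(A)^{1/2}$. So exponential tightness is inherited from the independent case \cite[Lemma~6.2.6]{DZ}. By \cite[Lemma~1.2.18]{DZ}, the LDP is full and $\mathcal G$ is good.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:long}]
Let $u_N(t,\ul x)$ be the logarithm in the statement, and let $t\geq4$ be an integer. Switch off all drifts during $[0,1]$. H\"older's inequality, used as in \eqref{eq:holder} with $q=\sqrt t$, shows that this changes $u_N(t,\ul x)$ by at most $cN\sqrt t$. After this change, the position on the torus at time $1$ has density between $e^{-cN}$ and $e^{cN}$. So the oscillation of $u_N(t,\cdot)$ is at most $cN\sqrt t$.

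By Theorem~\ref{th:main} and Varadhan's lemma, $u_N(t,0)/N$ converges almost surely to a constant $u(t)$. The Markov property then gives, uniformly in $\ul x$ and $t'\geq t$,
\[
\frac{u_N(t',\ul x)}{Nt'}=\frac{u(t)}t+O\Big(\frac1{\sqrt t}+\frac t{t'}\Big)+o_N(1).
\]
Thus $u(t)/t$ is a Cauchy sequence, and its limit is $\Lambda_\infty(\mathcal V)$.
\end{proof}

\section{Planted models}\label{sec:planted}
This section measures how much the law of $J$ changes when a configuration is planted with prescribed local fields. We bound the change by a number $\cB_*$. We then show that, near a TAP state, the likelihood ratio is at least about $e^{N\cB_*}$.

\subsection{Definition and Gaussian computations}
\begin{definition}
A \emph{planted model} consists of $\kappa>0$, a pair $(y,z)$ of random variables with values in Polish spaces, and a bounded measurable function $w=(v,h)\in\R^k\times\R^k$ of $(y,z)$. We call $y$ the \emph{label} and $z$ the \emph{mark}. Take $N$ independent copies of $(y,z)$, and let $W=(V,H)$ be the matrix with rows $w_i$. Given these, draw $J$ from $e^{\ell}\,\dd\gamma$, where
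\[
\ell=-\frac\kappa2|JV-H|^2-\ln\sZ(W),\qquad\sZ(W)=\int e^{-\frac\kappa2|JV-H|^2}\gamma(\dd J).
\]
We set $K_N=\frac1N\cH\big(\law(J,\ul z)\,|\,\gamma\otimes\law(\ul z)\big)$.
\end{definition}

For a square integrable $w$, let $C=\E[ww^\top]$ and $Q=\E[vv^\top]$. Define an operator on $\R^k$-valued random variables by
\[
\cK\xi=Q\xi+\E[v\xi^\top]v.
\]
It is self-adjoint. It is nonnegative, because $\E[\xi\cdot\cK\xi]=\frac12\E(\xi\cdot\tilde v+v\cdot\tilde\xi)^2$ for an independent copy $(\tilde v,\tilde\xi)$. Put
\[
g_0=(\kappa^{-1}+\cK)^{-1}h,\qquad\sz(C)=-\tfrac12\ln\det(1+\kappa Q)-\tfrac12\E[h\cdot g_0].
\]
The operator $\cK$ preserves linear functions of $w$. Hence $\sz$ depends only on $C$, and it is additive over mutually orthogonal groups of coordinate pairs $(v_a,h_a)$. Realizing $w$ as $C^{1/2}$ times a standard Gaussian vector shows that $\sz$ is continuous.

Under $\gamma$, the matrix $JV$ is centered Gaussian. Its covariance $\cK_N$ is the operator $\cK$ of the empirical law of the rows of $W$. The second term of $\cK_N$ has rank at most $k^2$. Gaussian integration therefore gives, uniformly in the labels,
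\begin{equation}\label{eq:z}
\ln\sZ(W)=N\sz(W^\top W/N)+O(1).
\end{equation}
In particular $\ell\leq cN$. So $K_N\leq c$, and $\|J\|\leq c$ with high probability.

Given the labels and marks, $G=\kappa(H-JV)$ is Gaussian, with mean $(\kappa^{-1}+\cK_N)^{-1}H$ and covariance $\kappa^2\cK_N(1+\kappa\cK_N)^{-1}\preceq\kappa$. The mean has bounded entries. Thus each exponential moment of $|G|^2/N$ stays bounded as $N\to\infty$, and $U=(V,G)$ satisfies
\begin{equation}\label{eq:Sigma}
\frac{U^\top U}N\longrightarrow\Sigma:=\begin{pmatrix}Q&\E[vg_0^\top]\\ \E[g_0v^\top]&\E[g_0g_0^\top]+\kappa^2Q(1+\kappa Q)^{-1}\end{pmatrix}\quad\text{in probability.}
\end{equation}

\subsection{The one-site model}
Let $0\preceq R\preceq\Sigma$. Under a reference law $\E^0$, take $(y,z)$, $\bar\zeta\sim\Nor(0,R)$ and $\zeta-\bar\zeta\sim\Nor(0,\Sigma-R)$ independent. Write $\zeta=(\zeta_1,\zeta_2)\in\R^k\times\R^k$. The \emph{one-site model at $R$} is the law with density
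\[
\rho(w,\zeta)=c(w)\exp\Big(-\frac\kappa2|\zeta_1-h|^2+\zeta_2\cdot v\Big),
\]
where $c(w)$ is chosen so that the law of $(y,z)$ is unchanged. Put $g=\kappa(h-\zeta_1)$ and $u=(v,g)$. If $S$ exchanges the two halves of $\R^{2k}$, then $\nabla_\zeta\ln\rho=Su$. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\E[\zeta-\bar\zeta\,|\,y,z,\bar\zeta]=(\Sigma-R)\,S\,\E[u\,|\,y,z,\bar\zeta].
\end{equation}
The first half of this identity reads
\begin{equation}\label{eq:gmean}
\E[g\,|\,y,z,\bar\zeta]=\big(\kappa^{-1}+(\Sigma-R)_{11}\big)^{-1}\big(h-\bar\zeta_1-(\Sigma-R)_{12}v\big).
\end{equation}
Given $(y,z,\bar\zeta)$, the vector $g$ is Gaussian with covariance $\kappa^2(\Sigma-R)_{11}(1+\kappa(\Sigma-R)_{11})^{-1}$.

Taking $R=0$, we find $\E[g|y,z]=g_0$, and hence
\begin{equation}\label{eq:self}
\E[uu^\top]=\Sigma.
\end{equation}
This identity characterizes $\Sigma$. Indeed, if it holds for the model built with another nonnegative matrix, then \eqref{eq:gmean} at $R=0$ gives $(\kappa^{-1}+\cK)\E[g|y,z]=h$, and that matrix is given by \eqref{eq:Sigma}.

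We write $\bar u,\bar w,\bar g,\dots$ for conditional expectations given $(z,\bar\zeta)$, and set
\begin{gather*}
\Gamma(R)=\E[\bar u\bar u^\top],\qquad C_R=\E[(w-\bar w)(w-\bar w)^\top],\qquad I_R=I(y;\bar\zeta\,|\,z),\\
\cB(R)=\sz(C_R)-\sz(C)-\frac1{2\kappa}\E|\bar g|^2-I_R.
\end{gather*}
Note that $I_R\leq\E\ln\rho<\infty$. We call $R$ a \emph{fixed point} if $\Gamma(R)=R$.

\subsection{The cavity bound}
Given $s_N\geq0$, let $\cO=(J,\ul z,Y)$, where $Y=\sqrt{s_N}\,W+\Xi$ and $\Xi$ has independent standard Gaussian entries. \emph{Replicas} $\ul y^1,\ul y^2,\dots$ are independent samples from the law of $\ul y$ given $\cO$.

\begin{proposition}\label{prop:cavity}
One can choose $s_N\leq N^{-1/2}$ so that the following holds. For every subsequence, there are a further subsequence and a random fixed point $R$ such that, along it, $(W^1)^\top W^2/N$ converges in law to $C-C_R$ and
\[
\limsup K_N\leq\mathbf E\,\cB(R).
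\]
Here $\mathbf E$ denotes the average over $R$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:cavity}]
\emph{Step 1: removing a site.} Let $P$ be the planted law. A superscript $-$ will refer to the first $N-1$ sites. Define $P^0$ in the same way as $P$, except that the Gaussian weight is $\exp(-\frac\kappa2|J^-V^--H^-|^2)$ and the last row of $Y$ is pure noise. Under $P^0$, the vector $\mathbf r=(J_{Nj})_{j<N}$ has independent $\Nor(0,1/N)$ entries and is independent of everything else. Let $G^-=\kappa(H^--J^-V^-)$ and $\zeta=(V^-,G^-)^\top\mathbf r$. The ratio of the two Gaussian weights is
\[
\exp\Big(-\frac\kappa2|\zeta_1+J_{NN}v_N-h_N|^2+\zeta_2\cdot v_N-\frac\kappa2|\mathbf r|^2|v_N|^2\Big).
\]
This ratio and $\rho(w_N,\zeta)$ are bounded in $L^2(P^0)$, even conditionally on the labels and marks. Moreover $|\mathbf r|\to1$, $J_{NN}\to0$, $s_N\to0$, and \eqref{eq:Sigma} also holds for $(V^-,G^-)$ under $P^0$. Normalizing, we obtain
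\begin{equation}\label{eq:dens}
\frac{\dd P}{\dd P^0}-\rho(w_N,\zeta)\longrightarrow0\quad\text{in }L^1(P^0).
\end{equation}

\emph{Step 2: overlaps.} Observe $sW+\mathsf B_s$, where $\mathsf B$ is a matrix Brownian motion. The posterior mean of $W$ is then a martingale in $s$, and its diffusion coefficient is the posterior covariance. Therefore
\[
\int_0^\infty\E|\Cov(W|J,\ul z,sW+\mathsf B_s)|^2\,\dd s\leq\E|W|^2\leq cN.
\]
The same holds for $W^-$ under $P^0$. Choose $s_N\leq N^{-1/2}$ at which both integrands are $O(N^{3/2})$.

The matrix $X=(V,H,G)$ is the image of $W$ under an $\cO$-measurable linear map, whose norm is bounded with high probability. Let $\mathbf R_N=\E[X|\cO]^\top\E[X|\cO]/N$. Chebyshev's inequality gives, for distinct replicas,
\begin{equation}\label{eq:overlap}
(X^a)^\top X^b/N-\mathbf R_N\longrightarrow0\quad\text{in probability.}
\end{equation}
The same holds under $P^0$ for $X^-=(V^-,H^-,G^-)$ and its matrix $\mathbf R_N^-$. Extract a subsequence along which $\mathbf R_N^-$ converges in law to some $\mathbf R$. Let $R$ be the $(v,g)$ block of $\mathbf R$.

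\emph{Step 3: the limit of one site.} Under $P^0$, the vectors $\zeta^a$ of the replicas are Gaussian given the matrices $(X^-)^a$. In the limit, their covariance is $\Sigma$ for equal replicas and $R$ for distinct ones. So $0\preceq R\preceq\Sigma$. Given $\mathbf R$, the limit of $(z_N,(y_N^a,w_N^a,\zeta^a)_{a\geq1})$ consists of copies of the reference one-site law that are independent given $(z,\bar\zeta)$.

The law of $m$ replicas under $P$ has density $\mathsf L^{1-m}\prod_{a\leq m}(\dd P/\dd P^0)^a$ with respect to their law under $P^0$, where $\mathsf L=E_{P^0}[\dd P/\dd P^0|\cO]$. By \eqref{eq:dens}, $\mathsf L$ is within $c/\sqrt{m'}+o(1)$ in $L^1$ of the average of $\rho(w_N^a,\zeta^a)$ over $m'$ replicas. Hence it converges in law, jointly with the array, to $\E^0[\rho|z,\bar\zeta]>0$. The limiting density has mean one given $\mathbf R$.

By Le Cam's first and third lemmas, the replica laws under $P$ are contiguous to those under $P^0$. Their limit, given $\mathbf R$, consists of copies of the one-site model at $R$ that are independent given $(z,\bar\zeta)$. Contiguity and \eqref{eq:overlap} give $\mathbf R_N-\mathbf R_N^-\to0$ under $P$. The last row of $G^a$ is $\kappa(h_N^a-\zeta_1^a)+o(1)$.

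Let $X^a_N$ be the last row of $X^a$, written as a column. By exchangeability of the sites, for bounded continuous $\varphi$,
\[
E_P[\varphi(\mathbf R_N)\mathbf R_N]=E_P[\varphi(\mathbf R_N)X_N^1(X_N^2)^\top].
\]
By uniform integrability, $\mathbf R$ is almost surely the second moment matrix of $(\bar v,\bar h,\bar g)$ in the one-site model at $R$. So $R$ is a fixed point, and the $w$ block of $\mathbf R$ is $C-C_R$.

\emph{Step 4: entropy.} We have $NK_N=\E\ell-I(\ul y;J|\ul z)$ and $I(\ul y;J|\ul z)\geq I(\ul y;\cO|\ul z)-cs_NN$. Thus
\begin{equation}\label{eq:KN}
K_N\leq-\frac1{2\kappa}\E|g|^2-\sz(C)-\frac1NI(\ul y;\cO|\ul z)+o(1).
\end{equation}
Let $\mu_m$ be the law of $z$ together with $m$ conditionally independent copies of $y$. The chain rule gives
\begin{equation}\label{eq:chain}
mI(\ul y;\cO|\ul z)=\cH\big(\law(\ul z,\ul y^1,\dots,\ul y^m)\,|\,\mu_m^{\otimes N}\big)+I(\ul y^1,\dots,\ul y^m;\cO\,|\,\ul z).
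\end{equation}
Relative entropy is superadditive over sites and lower semicontinuous. So the lower limit of the first term, divided by $N$, is at least $\sum_{a\leq m}I(y^a;y^1,\dots,y^{a-1}|z)$, computed in the limit array of Step~3. The summands increase to $\mathbf EI_R$, because infinitely many replicas determine their common conditional law.

For the second term, let $o_1,\dots,o_{m-1}$ be an orthonormal basis of the vectors of $\R^m$ with zero sum. Put $W^{(b)}=\sum_ao_{ba}W^a$ and
\[
\ell_m=-\frac\kappa2\sum_b|JV^{(b)}-H^{(b)}|^2-\ln\sZ(W^{(1)},\dots,W^{(m-1)}).
\]
For fixed replicas, $\int e^{\ell_m}\dd\gamma=1$. By the variational formula for relative entropy, the second term of \eqref{eq:chain} is at least $\E\ell_m-NK_N$. By \eqref{eq:overlap}, the $W^{(b)}$ are asymptotically orthogonal, each with normalized Gram matrix $C_R$. Hence \eqref{eq:z} and the additivity of $\sz$ give
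\[
\frac{\E\ell_m}N\longrightarrow-(m-1)\,\mathbf E\Big[\frac1{2\kappa}\E|g-\bar g|^2+\sz(C_R)\Big].
\]
Divide \eqref{eq:chain} by $mN$, let $N\to\infty$ and then $m\to\infty$, and insert the result in \eqref{eq:KN}.
\end{proof}

\subsection{The optimal fixed point}
For the rest of this section we fix a model without marks, and write $\mu$ for the law of $y$. We assume that
\begin{equation}\label{eq:nondeg}
a\cdot v+a'\cdot h\ \text{ is almost surely constant only if }a'=0.
\end{equation}

By \eqref{eq:gmean}, $\E[u|y,\bar\zeta]-\bar u=M_R(w-\bar w)$, where $M_R$ is invertible and block triangular, and leaves the $v$ coordinate unchanged. For $t\in\R^{2k}$, let $\mathsf L_R(t)=\E^0\rho(w,t+\zeta-\bar\zeta)$. As a function of $\bar\zeta=t$, we have $\bar u=S\nabla\ln\mathsf L_R(t)$, and
\begin{equation}\label{eq:jac}
\nabla\bar v=\Cov(v,Su\,|\,\bar\zeta),\qquad\nabla\bar g=\Cov(g,Su\,|\,\bar\zeta)-\kappa\,(\mathrm{Id}_k\ \ 0).
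\end{equation}
These Jacobians are uniformly bounded. Define a linear map on symmetric matrices by
\[
\cL_R(\Upsilon)=\E[\nabla\bar u\,\Upsilon\,(\nabla\bar u)^\top].
\]
It preserves nonnegativity. The law of $y$ given $\bar\zeta=t$ has a positive density with respect to $\mu$. This density is continuous in $(R,t)$, and its logarithm is $O(1+|t|)$. It follows that $\Gamma$, $C_R$, $\cB$ and $\cL_R$ are continuous in $R$.

If $\Upsilon\succeq0$ and $R+\Upsilon\preceq\Sigma$, then
\begin{equation}\label{eq:dGamma}
\Gamma(R+\Upsilon)-\Gamma(R)=\int_0^1\cL_{R+t\Upsilon}(\Upsilon)\,\dd t.
\end{equation}
To see this, realize the variables $\bar\zeta$ at $R+t\Upsilon$ as a Brownian motion with covariance $\Upsilon$ under $\E^0$. Under the tilted law, the corresponding $\bar u$ form a martingale, and It\^o's formula gives its quadratic variation.

By Proposition~\ref{prop:cavity}, the compact set of fixed points is nonempty. Let $\cB_*$ be the maximum of $\cB$ on this set, and let $R_*$ be a maximizer of largest trace. Then
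\begin{equation}\label{eq:Kbound}
\limsup_{N\to\infty}K_N\leq\cB_*.
\end{equation}
From now on, bars refer to the one-site model at $R_*$. The \emph{centered model} is the planted model with label $y$, mark $\bar\zeta$, and $w'=w-\bar w$.

\begin{proposition}\label{prop:opt}
\textup{(i)} In the centered model, $K_N\to0$ and $(W'^1)^\top W'^2/N\to0$ in probability.

\textup{(ii)} The spectral radius of $\cL_{R_*}$ is at most one.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Primes will refer to the centered model. Let $\zeta'=\zeta-\E[\zeta|\bar\zeta]$. By \eqref{eq:ibp},
\[
\zeta'=\zeta-\bar\zeta-(\Sigma-R_*)S\bar u,\qquad\text{and}\qquad\zeta_1-h=\zeta_1'-h'-\bar g/\kappa.
\]
By the Cameron--Martin formula, the law of $\zeta'$ given $(y,\bar\zeta)$ is $\Nor(0,\Sigma-R_*)$ tilted by
\[
\exp\Big(-\frac\kappa2|\zeta_1'-h'-\bar g/\kappa|^2+\zeta_2'\cdot v-\zeta'\cdot S\bar u\Big)\ \propto\ \exp\Big(-\frac\kappa2|\zeta_1'-h'|^2+\zeta_2'\cdot v'\Big).
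\]
Moreover $u'=u-\bar u$, whose second moment matrix is $\Sigma-R_*$. Since \eqref{eq:self} characterizes $\Sigma'$, we get $\Sigma'=\Sigma-R_*$.

Let $0\preceq R'\preceq\Sigma'$ and $R=R_*+R'$. Under $\E^0$, split $\zeta-\bar\zeta$ into independent parts with covariances $R'$ and $\Sigma'-R'$. Subtract $R'S\bar u$ and $(\Sigma'-R')S\bar u$ from them. The same computation shows that this realizes the centered one-site model at $R'$. Observing its mark and its variable $\bar\zeta'$ amounts to observing $\bar\zeta$ and the first part. Their sum is a sufficient statistic, and it is the observation of the original one-site model at $R$. Consequently,
\[
\Gamma'(R')=\Gamma(R)-R_*,\qquad\cB'(R')=\cB(R)-\cB_*.
\]
By the choice of $R_*$, every nonzero fixed point of $\Gamma'$ has $\cB'<0$. Since $K_N\geq0$, the random fixed point in Proposition~\ref{prop:cavity} vanishes for every subsequence. This proves (i).

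For (ii), enlarge the mark so that it also reveals $y$, independently and with probability $\tau>0$. This does not change $\Sigma'$. The new functions satisfy
\[
\Gamma'_\tau(R')=\Gamma(R)-R_*+\tau M_RC_RM_R^\top,
\]
and $\cB'_\tau\to\cB'$ uniformly as $\tau\to0$. By Proposition~\ref{prop:cavity}, $\Gamma'_\tau$ has a fixed point $R'_\tau$ with $\cB'_\tau(R'_\tau)\geq0$. Any limit point as $\tau\to0$ is a fixed point of $\Gamma'$ with $\cB'\geq0$. So $R'_\tau\to0$. By \eqref{eq:dGamma},
\[
R'_\tau=\cL^\tau(R'_\tau)+\tau\Upsilon_\tau,\qquad\cL^\tau=\int_0^1\cL_{R_*+tR'_\tau}\dd t,\qquad\Upsilon_\tau=M_RC_RM_R^\top\big|_{R=R_*+R'_\tau}.
\]
Iterating gives $\sum_{j\geq0}(\cL^\tau)^j\Upsilon_\tau\preceq R'_\tau/\tau$.

Let $E_0$ be the range of $\Cov(v)$. The conditional laws of $y$ are equivalent to $\mu$. So, by \eqref{eq:nondeg}, both $C_R$ and $\Upsilon_\tau$ have range $E_0\times\R^k$. By \eqref{eq:jac}, this space contains the range of every $\nabla\bar u$. Hence, for each $\Upsilon\succeq0$, $\cL^\tau(\Upsilon)$ is dominated by a multiple of $\Upsilon_\tau$, and $(\cL^\tau)^j\Upsilon\to0$. Thus $\cL^\tau$ has spectral radius less than one. Since $\cL^\tau\to\cL_{R_*}$, (ii) follows.
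\end{proof}

\subsection{The weight of a TAP state}
\begin{definition}
An \emph{$\eps$-center} for a symmetric matrix $J'$ is a matrix $W^*=(V^*,H^*)\in\R^{N\times2k}$ such that the empirical law of its rows is within $d_2$-distance $\eps$ of $\law(\bar w)$, and
\[
|J'V^*-H^*|\leq\sqrt N\,(\|\bar g\|_2/\kappa+\eps).
\]
\end{definition}

\begin{proposition}\label{prop:center}
Let $T_N$ be permutation invariant sets of labels with $\mu^{\otimes N}(T_N)\to1$. Let $c_1>0$ and $\eps\in(0,1)$. For large $N$, the following holds for all $J$ with $\|J\|\leq3$, outside a set of $\gamma$-measure at most $e^{-N}$. If $\|J'\|\leq10$, $|J'-J|\leq c_1$, and $J'$ has an $\eps$-center, then
\[
\int_{T_N}e^{\ell(\ul y,J')}\mu^{\otimes N}(\dd\ul y)\geq e^{N(\cB_*-c\eps)}.
\]
The constant $c$ depends only on the planted model.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:center}]
We use many orthogonal replicas, as in \cite{Sub}. Let $m$ be a large integer. For labels $\ul y^1,\dots,\ul y^m$, let $W^{\rm av}=\frac1m\sum_aW^a$. Given $\hat W\in\R^{N\times2k}$, let $A(\hat W)\subset T_N^m$ be defined by the conditions
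\begin{gather*}
|W^{\rm av}-\hat W|\leq2\eps\sqrt N,\qquad\ln\sZ(W^a)\leq N(\sz(C)+\eps)\quad(a\leq m),\\
\big\|(V^1-V^{\rm av},\dots,V^m-V^{\rm av})\big\|\leq(1+\|C\|^{1/2})\sqrt N.
\end{gather*}
Set
\[
\Psi(J,\hat W)=\frac1m\ln\int_{A(\hat W)}\exp\Big(-\frac\kappa2\sum_a|J(V^a-V^{\rm av})-(H^a-H^{\rm av})|^2\Big)\dd\mu^{\otimes Nm}.
\]
Fix $c_0\geq10$ such that $\|J\|\leq c_0$ with high probability in the centered model. By the operator norm condition, $\Psi(\cdot,\hat W)$ is $(cN/\sqrt m)$-Lipschitz on the convex set $\{\|J\|\leq c_0\}$. We extend it from this set with the same constant.

\emph{Step 1: one good $\hat W$.} Let $\hat w$ be a function of $\bar w$ with finitely many values, say $k_\eps$ of them, such that $|\hat w-\bar w|\leq\eps$. Consider replicas in the centered model, and let $\hat W$ have rows $\hat w_i$. By Proposition~\ref{prop:opt}(i), the $W'^a$ are asymptotically orthogonal, with normalized Gram matrix $C_{R_*}\preceq C$. Each $\ul y^a$ has law $\mu^{\otimes N}$. So, for $m$ large, the replicas belong to $A(\hat W)$ with high probability.

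With respect to $\mu^{\otimes N}$, the conditional law of $\ul y$ given $\cO$ has density
\[
\frac1{\mathcal Z}\ \prod_i\frac{\dd\mu(\cdot|\bar\zeta_i)}{\dd\mu}(y_i)\ \frac{e^{-\frac\kappa2|JV'-H'|^2}}{\sZ(W')}\ e^{\sqrt{s_N}\langle Y,W'\rangle-s_N|W'|^2/2}.
\]
Here $\mathcal Z$ is the density of the law of $\cO$ with respect to a probability measure, so $\mathcal Z\geq1/N$ with high probability. By the law of large numbers and \eqref{eq:z}, at each replica the above density is, with high probability, at most
\[
\exp\Big(-\frac\kappa2|JV'-H'|^2+N\big(I_{R_*}-\sz(C_{R_*})+\eps\big)\Big).
\]
The sum of squares in $\Psi$ is at most $\sum_a|JV'^a-H'^a|^2$. Therefore, with high probability,
\begin{equation}\label{eq:Psi}
\Psi(J,\hat W)\geq N\big(\sz(C_{R_*})-I_{R_*}-2\eps\big),
\end{equation}
and the empirical law of $\hat W$ is within $d_2$-distance $2\eps$ of $\law(\bar w)$. Since $K_N\to0$ in the centered model, \eqref{eq:entineq} and Fubini's theorem provide a deterministic $\hat W$ with the second property, for which \eqref{eq:Psi} has $\gamma$-probability $e^{-o(N)}$.

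\emph{Step 2: all its permutations.} Permuting the rows of $\hat W$ gives at most $k_\eps^N$ matrices,  and $\gamma$ is permutation invariant. By \eqref{eq:conc}, outside a set of measure $2k_\eps^Ne^{-m\eps^2N/c}$, all these matrices satisfy \eqref{eq:Psi} with $4\eps$ in place of $2\eps$. For $m$ large, this measure is at most $e^{-N}$, and replacing $J$ by $J'$ changes $\Psi$ by at most $\eps N$.

Let $W^*$ be an $\eps$-center for $J'$. Some permutation of $\hat W$ is within $3\eps\sqrt N$ of $W^*$. On the corresponding set $A$, we have $|J'V^{\rm av}-H^{\rm av}|\leq\sqrt N(\|\bar g\|_2/\kappa+c\eps)$. Now $\sum_a|J'V^a-H^a|^2$ equals $m|J'V^{\rm av}-H^{\rm av}|^2$ plus the sum of squares in $\Psi$. Hence
\[
\frac1N\ln\int_{T_N}e^{\ell(\ul y,J')}\dd\mu^{\otimes N}\geq\sz(C_{R_*})-I_{R_*}-\frac{\|\bar g\|_2^2}{2\kappa}-\sz(C)-c\eps=\cB_*-c\eps.\qedhere
\]
\end{proof}

\section{The local fields of a Gibbs sample}\label{sec:local}
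We return to the model \eqref{eq:Z} with $J\sim\gamma$, and set $\bar\phi=\limsup\phi_N$. The letter $n$ will run along a subsequence on which $\phi_n\to\bar\phi$. To have independent randomness at our disposal, we enlarge the spin $\sigma$ to $x\in\mathcal X=\mathcal S\times[0,1]^{\mathbb N}$. The new \emph{auxiliary} coordinates are independent and uniform under $p$, and $\Phi_n$ does not depend on them.

\subsection{A limiting operator}
For each $m\geq0$, fix a countable family of bounded Lipschitz functions on $\mathcal X\times\R^m$. We ask that each function depend on finitely many coordinates, and that the family be dense in $L^2$ of every probability measure. For $m=0$, it contains the constant $1$ and the components of $f$.

Let $\mathcal T$ be the countable set of formal expressions, or \emph{terms}, generated by the following rule: if $t_1,\dots,t_m$ are terms and $\varphi$ is in the $m$-th family, then $\varphi(x,Jt_1,\dots,Jt_m)$ is a term. Given $(J,\ul x)$, each term defines a vector of $\R^n$, the function $\varphi$ being applied site by site. Let $\nu_n$ be the empirical law of $(x_i,((Jt)_i)_{t\in\mathcal T})$ on $\Omega=\mathcal X\times\R^{\mathcal T}$. On $\{\|J\|\leq3\}$, it stays in a fixed compact set.

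Draw $J$ from $\gamma$, and $\ul x$ from the Gibbs measure $e^{n\Phi_n}p^{\otimes n}/Z_n$. Along a further subsequence, $\nu_n$ converges in law. Fix $\nu$ in the support of the limit. Then, by \eqref{eq:conc} and \eqref{eq:lip}, there is a sequence $\delta_n\to0$ such that the event
\begin{equation}\label{eq:En}
E_n=\big\{\|J\|\leq3,\ d(\nu_n,\nu)\leq\delta_n,\ \ln Z_n\geq n(\bar\phi-\delta_n)\big\}
\end{equation}
has probability at least $1/n$ for large $n$.

Each term is a bounded continuous function on $\Omega$, and the terms are dense in $L^2(\nu)$. Let $\sJ t$ be the coordinate of $\Omega$ indexed by $t$. Passing to the limit on $E_n$ gives
\[
\Big\|\sum_ja_j\sJ t_j\Big\|_2\leq3\Big\|\sum_ja_jt_j\Big\|_2,\qquad\langle\sJ t,t'\rangle=\langle t,\sJ t'\rangle.
\]
So $\sJ$ extends to a bounded self-adjoint operator on $L^2(\nu)$. By the law of large numbers, for any finite set of terms, the auxiliary coordinates that do not occur in them are uniform and independent under $\nu$. They are also independent of the other coordinates of $x$ and of the corresponding $\sJ t$. We put
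\[
\Phi_\nu=F(\law(\sigma))+\E\,\theta(\sigma,\sJ f).
\]

\subsection{Query schemes and their cost}
\begin{definition}
A \emph{scheme} is a linearly independent sequence $\mathbf t=(t_1,\dots,t_m)$ in $L^2(\nu)$ such that each $t_l$ is measurable with respect to $\cF_{l-1}$, the $\sigma$-field generated by $x,\sJ t_1,\dots,\sJ t_{l-1}$. It is \emph{elementary} if each $t_l$ is a term $\varphi_l(x,\sJ t_1,\dots,\sJ t_{l-1})$. Let $e_1,\dots,e_m$ be its Gram--Schmidt orthonormalization, and let
\[
\eta_l=\sJ e_l-\sum_{j<l}\langle\sJ e_l,e_j\rangle e_j=\sJ e_l-\sum_{j<l}\langle e_l,\eta_j\rangle e_j.
\]
The \emph{cost} of the scheme is
\[
\cD(\mathbf t)=\cH\big(\law(x,\eta_1,\dots,\eta_m)\,|\,p\otimes\Nor(0,1)^{\otimes m}\big)-\frac14\sum_l\langle\eta_l,e_l\rangle^2.
\]
We let $\cD_*$ be the supremum of $\cD$ over all schemes.
\end{definition}

The $l$-th query adds $\cH_l-\frac14\langle\eta_l,e_l\rangle^2$ to the cost, where $\cH_l=\E\,\cH(\law(\eta_l|\cF_{l-1})|\Nor(0,1))$. Suppose $\cH_l<\infty$. Conditional monotone rearrangement of $\eta_l$ gives an $\cF_l$-measurable standard Gaussian $\xi_l$ that is independent of $\cF_{l-1}$. By Talagrand's inequality \cite{Tal}, $\|\eta_l-\xi_l\|_2^2\leq2\cH_l$. Since $\langle\xi_l,e_l\rangle=0$, we get
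\begin{equation}\label{eq:transport}
\cH_l-\tfrac14\langle\eta_l,e_l\rangle^2\geq\tfrac14\|\eta_l-\xi_l\|_2^2.
\end{equation}
In particular, extending a scheme cannot lower its cost.

Every scheme is an $L^2$ limit of elementary ones, and an elementary initial segment can be kept unchanged. To see this, choose $\varphi_m,\varphi_{m-1},\dots$ in this order, each with an error that is small compared with the inverse Lipschitz constants of those already chosen. The cost is lower semicontinuous under such limits. So suprema of costs may be taken over elementary schemes.

For an elementary scheme, let $x'$ consist of $\sigma$ and the auxiliary coordinates that occur in the scheme. Replacing $x$ by $x'$ does not change the cost. Let $\mathcal U_n(\mathbf t,r)$ be the set of $(J,\ul x)$ such that $\|J\|\leq3$ and the empirical law of $(x'_i,(Jt_1)_i,\dots,(Jt_m)_i)$ is within distance $r$ of the corresponding law under $\nu$.

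\begin{proposition}\label{prop:first}
For every elementary scheme,
\begin{equation}\label{eq:first}
\lim_{r\to0}\limsup_{n\to\infty}\frac1n\ln(\gamma\otimes p^{\otimes n})(\mathcal U_n(\mathbf t,r))\leq-\cD(\mathbf t).
\end{equation}
Consequently $\bar\phi\leq\Phi_\nu-\cD_*$, and $\cD_*$ is finite.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Under $\gamma\otimes p^{\otimes n}$, orthogonalize the vectors $t_l\in\R^n$ into vectors $\mathbf e_l$ of norm $\sqrt n$. In degenerate cases, take a measurable choice orthogonal to the previous vectors. Let $\tilde\eta_l$ be the projection of $J\mathbf e_l$ orthogonally to $\mathbf e_1,\dots,\mathbf e_{l-1}$, plus an independent standard Gaussian vector in their span.

Given $\ul x,\tilde\eta_1,\dots,\tilde\eta_{l-1}$, the vector $\mathbf e_l$ is known, and $\tilde\eta_l$ has law $\Nor(0,\mathrm{Id}+\mathbf e_l\mathbf e_l^\top/n)$. So $(\ul x,\tilde\eta_1,\dots,\tilde\eta_m)$ has density
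\[
2^{-m/2}\exp\Big(\frac1{4n}\sum_l(\tilde\eta_l\cdot\mathbf e_l)^2\Big)
\]
with respect to $(p\otimes\Nor(0,1)^{\otimes m})^{\otimes n}$.

On $\mathcal U_n(\mathbf t,r)$, the quantities $t_l\cdot t_j/n$ and $t_l\cdot Jt_j/n$ are within $o_r(1)$ of $\langle t_l,t_j\rangle$ and $\langle t_l,\sJ t_j\rangle$, because terms are bounded and $\|J\|\leq3$. With conditional probability at least $1/2$, the added Gaussian vectors have norm at most $c$. In that case the density is at most $\exp\big(\frac n4\sum_l\langle\eta_l,e_l\rangle^2+n\,o_r(1)\big)$, and the empirical law of $(x'_i,\tilde\eta_{1,i},\dots,\tilde\eta_{m,i})$ is within $o_r(1)+o_n(1)$ of $\law(x',\eta_1,\dots,\eta_m)$. Sanov's theorem gives \eqref{eq:first}.

For large $n$, we have $E_n\subset\mathcal U_n(\mathbf t,r)$. On $E_n$, the Gibbs density is at most $e^{n(\Phi_\nu-\bar\phi+o(1))}$. Thus $(\gamma\otimes p^{\otimes n})(E_n)\geq e^{-n(\Phi_\nu-\bar\phi+o(1))}$, and $\cD(\mathbf t)\leq\Phi_\nu-\bar\phi$.
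\end{proof}

\section{Convergence of the free energy}\label{sec:conv}
We now prove that $\liminf\phi_N\geq\bar\phi$. Two schemes are used. A short one provides a first moment bound that tolerates small errors. A longer one makes the errors small.

\subsection{Choice of the planted model}
Fix $\delta_0\in(0,1/50)$. Choose an elementary scheme $\mathbf t_0$ with $\cD(\mathbf t_0)>\cD_*-\delta_0$. By appending queries, we may assume that its span contains $1$ and the components of $f$. By Proposition~\ref{prop:first}, there is $r>0$ such that, for large $n$,
\begin{equation}\label{eq:U}
(\gamma\otimes p^{\otimes n})(\mathcal U_n(\mathbf t_0,r))\leq e^{-n(\cD_*-\delta_0)}.
\end{equation}
Let $\delta\in(0,\delta_0)$ be small. How small depends only on $\mathbf t_0$ and $r$, and is specified in the proof of Proposition~\ref{prop:small}. Extend $\mathbf t_0$ to an elementary scheme $\mathbf t$, of length $k$ say, such that
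\begin{equation}\label{eq:max}
\text{no extension of $\mathbf t$ has cost larger than $\cD(\mathbf t)+\delta$.}
\end{equation}

Put $v=(e_1,\dots,e_k)$ and $h^0=\sJ v$. Then $v$ is bounded, $Q=\mathrm{Id}$, and $v_l$ is a function of $(x',h^0_1,\dots,h^0_{l-1})$. Let $\upsilon\in[0,1]^k$ consist of unused auxiliary coordinates. For $\iota>0$, set
\[
h=h^0\mathbf 1_{\{|h^0|\leq1/\iota\}}+\iota\upsilon,\qquad y=(x',h^0,\upsilon),\qquad w=(v,h).
\]
For each $\kappa$, this is a planted model without marks, and it satisfies \eqref{eq:nondeg}.

Since $\cD(\mathbf t)<\infty$, the pair $(x',h^0)$ has a density $\mathsf m$ with respect to $p\otimes\mathrm{Leb}$, and $\ln\mathsf m$ is integrable. Let $T_N$ be the set of labels whose empirical law, and whose empirical means of $\ln\mathsf m$, $ww^\top$ and $|h-h^0|^2$, are within $\eps_N$ of their limits. We let $\eps_N\to0$ so slowly that $\mu^{\otimes N}(T_N)\to1$.

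For a given $J$, define a second law $\mathsf P^J$ on labels. Draw $(x_i',\upsilon_i)$ from $p$. Then generate the columns of $H^0$ one after the other, in such a way that $H^0-JV$ has independent $\Nor(0,1/\kappa)$ entries.

\begin{lemma}\label{lem:param}
One can choose $\kappa$, and then $\iota$, so that the following hold for large $N$.
\begin{enumerate}
\item[(a)] $\|h-h^0\|_2+\|g\|_2/\kappa<\sqrt\delta$.
\item[(b)] $\mathsf P^J(|JV-H^0|^2>\delta N)\leq e^{-N\cD_*}$ for all $J$.
\item[(c)] If $\ul y\in T_N$ and $|JV-H|\leq(10\sqrt k+\|h^0\|_2+2)\sqrt N$, then
\[
e^{\ell(\ul y,J)}\frac{\dd\mu^{\otimes N}}{\dd\mathsf P^J}(\ul y)\leq e^{N(\cD_*+\delta)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:param}]
The matrix $M=\E[h^0v^\top]$ is symmetric. So $h^0=\cK\xi$, with $\xi=h^0-\frac12Mv$. It follows that $\|g_0\|_2\leq\|\xi\|_2+\kappa\|h-h^0\|_2$. Since $\|g\|_2^2\leq\|g_0\|_2^2+k\kappa$, (a) holds for $\kappa$ large and $\iota$ small. Item (b) is a chi-square tail bound, valid for $\kappa$ large.

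The change of variables from $h^0$ to $(\eta_1,\dots,\eta_k)$ is triangular, with unit Jacobian. Moreover $\sum_l\|\eta_l\|_2^2=\|h^0\|_2^2-\sum_{j<l}M_{jl}^2$ and $\langle\eta_l,e_l\rangle=M_{ll}$. Hence
\[
\cD(\mathbf t)=\E\ln\mathsf m+\frac k2\ln2\pi+\frac12\E[h^0\cdot\xi].
\]
The logarithm of the left side in (c) equals
\[
\sum_i\ln\mathsf m(x_i',h_i^0)-\ln\sZ(W)-\frac{Nk}2\ln\frac\kappa{2\pi}+\frac\kappa2\big(|JV-H^0|^2-|JV-H|^2\big).
\]
Now $\E[h^0\cdot(\kappa^{-1}+\cK)^{-1}h^0]\leq\E[h^0\cdot\xi]$. By \eqref{eq:z}, the last display is therefore at most
\[
N\Big(\cD(\mathbf t)+\frac k2\ln(1+\kappa^{-1})+o_\iota(1)+o_N(1)\Big),
\]
where $o_\iota(1)\to0$ as $\iota\to0$ for fixed $\kappa$. This gives (c).
\end{proof}

We fix these parameters. The objects $R_*$, $\cB_*$ and the bars now refer to this planted model.

\subsection{Finding the TAP state near the Gibbs sample}
\begin{lemma}\label{lem:tap}
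For every $\eps>0$, there are a random vector $w^*=(v^*,h^*)$ on $(\Omega,\nu)$ with the law of $\bar w$, and a symmetric finite rank operator $\Delta$ with Hilbert--Schmidt norm at most $\sqrt{40\delta}$, such that
\[
\|(\sJ+\Delta)v^*-h^*\|_2\leq\|\bar g\|_2/\kappa+\eps.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tap}]
We write $[\,\cdot\,]_1$ for the first $k$ rows of a vector or matrix.

\emph{Step 1: the one-site model.} In the one-site model at $R_*$, put
\[
A=\E[\bar uv^\top],\qquad\psi=\bar u-Av,\qquad A'=\E[\psi g^\top],\qquad R^\perp=\E[\psi\psi^\top],\qquad O=\E\nabla\bar v.
\]
Recall that $R_*$ is a fixed point and that $Q=\mathrm{Id}$. Under $\E^0$, the vector $\bar\zeta-A\zeta_1$ is therefore independent of $\zeta_1$. Its covariance is $R^\perp$, and its covariance with $\zeta_2$ is $A'$. After tilting,
\begin{equation}\label{eq:rep}
\bar\zeta=A\zeta_1+A'v+X,\qquad X\sim\Nor(0,R^\perp)\text{ independent of }(y,\zeta_1).
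\end{equation}
We also have
\begin{equation}\label{eq:two}
\E[[\psi]_1\zeta_1^\top]=OA+[A']_1,\qquad[\bar\zeta]_1+O\bar u=\bar h-\bar g/\kappa.
\end{equation}
The first identity is Gaussian integration by parts under $\E^0$, together with $\E[\psi v^\top]=0$. For the second, \eqref{eq:jac} gives $O=[(\Sigma-R_*)S]_1$, so both sides equal $\E[\zeta_1|\bar\zeta]$ by \eqref{eq:ibp}.

\emph{Step 2: the iteration.} Using further auxiliary coordinates, realize $(\zeta_1,X_0)$ on $\Omega$ so that $(y,\zeta_1,X_0)$ has the law of $(y,\zeta_1,X)$. These variables are $\cF_k$-measurable. Fix $\beta\in(0,1)$. Given $X_t$, let
\[
\bar\zeta_t=A\zeta_1+A'v+X_t,\qquad\psi_t=\bar u(\bar\zeta_t)-Av.
\]
Append to the scheme, one at a time, the components of $\psi_t$ that are not already in its span. For $\varphi$ in the span of the $e_l$ with $l>k$, let $\widehat\varphi=\sum_{l>k}\langle\varphi,e_l\rangle\xi_l$, with the $\xi_l$ of \eqref{eq:transport}. Define
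\[
X_{t+1}=\sqrt{1-\beta}\,\widehat{\psi_t}+\sqrt\beta\,X_0.
\]
The $\xi_l$, $l>k$, are independent standard Gaussians, independent of $\cF_k$. By induction, the $X_t$ are jointly Gaussian and independent of $(y,\zeta_1)$, each has law $\Nor(0,R^\perp)$, and $\psi_t$ is orthogonal to $v$.

The matrix $\E[X_tX_{t+1}^\top]$ is symmetric. This is clear for $t=0$. If it holds at $t$, then the pair $(X_t,X_{t+1})$ is exchangeable, so $\E[\psi_t\psi_{t+1}^\top]$ is symmetric, and it holds at $t+1$.

For an exchangeable centered Gaussian pair and a Lipschitz function $\varphi$,
\[
\E(\varphi(X)-\varphi(X'))^2\leq\E\big[\nabla\varphi(X)^\top\Cov(X-X')\nabla\varphi(X)\big].
\]
Indeed, whiten $X$, diagonalize the cross covariance, expand $\varphi$ in Hermite polynomials, and use $1-\prod_j\lambda_j^{n_j}\leq\sum_jn_j(1-\lambda_j)$ for $\lambda_j\in[-1,1]$. Applying this conditionally on $(y,\zeta_1)$, we get
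\[
\Cov(X_{t+2}-X_{t+1})=(1-\beta)\E[(\psi_{t+1}-\psi_t)(\psi_{t+1}-\psi_t)^\top]\preceq(1-\beta)\cL_{R_*}\big(\Cov(X_{t+1}-X_t)\big).
\]
By Proposition~\ref{prop:opt}(ii), $X_{t+1}-X_t$ and $\psi_{t+1}-\psi_t$ tend to $0$ in $L^2$.

\emph{Step 3: correcting the operator.} Stop after appending $\psi_t$, and let $\Pi$ be the projection on the span of all the $e_l$. Define $\sJ'$ on this span by $\sJ'v=\zeta_1$ and, for $\varphi$ orthogonal to $v$,
\begin{equation}\label{eq:Jprime}
\sJ'\varphi=\widehat\varphi+\sum_{j>k}\langle\varphi,\xi_j\rangle e_j+\E[\varphi\zeta_1]\cdot v.
\end{equation}
Since $\E[\zeta_1|y]=\cK g_0$, the matrix $\E[\zeta_1v^\top]=\E[g_0v^\top]+\E[vg_0^\top]$ is symmetric. It then follows from \eqref{eq:Jprime} that $\Pi\sJ'\Pi$ is symmetric.

Let $\mathsf d_l=(\zeta_1-h^0)_l$ for $l\leq k$, and $\mathsf d_l=\xi_l-\eta_l$ for $l>k$. By Lemma~\ref{lem:param}(a), \eqref{eq:transport} and \eqref{eq:max}, we have $\sum_l\|\mathsf d_l\|_2^2\leq5\delta$. As $\langle e_l,\xi_j\rangle=0$ for $j\geq l$,
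\[
(\sJ'-\sJ)e_l=\mathsf d_l+\mathbf 1_{\{l>k\}}\sum_{j<l}\langle e_l,\mathsf d_j\rangle e_j.
\]
By Bessel's inequality, $\Delta_0=(\sJ'-\sJ)\Pi$ has squared Hilbert--Schmidt norm at most $20\delta$. The operator $\Delta=\Delta_0+\Delta_0^*-\Pi\Delta_0$ is symmetric, satisfies $\Delta\Pi=\Delta_0$, and has squared norm at most $40\delta$. This bound does not depend on the number of iterations.

\emph{Step 4: the TAP equation.} Let $w^*=\bar w(\bar\zeta_t)$, so that $v^*=[A]_1v+[\psi_t]_1$. By Stein's lemma, $\E[[\psi_t]_1\xi_j]=\sqrt{1-\beta}\,O\,\E[\psi_{t-1}e_j]$ for $t\geq1$. With \eqref{eq:two} and \eqref{eq:Jprime}, this gives
\[
\sJ'v^*=[A]_1\zeta_1+[\widehat{\psi_t}]_1+\sqrt{1-\beta}\,O\psi_{t-1}+(OA+[A']_1)v.
\]
Take $\beta$ small and then $t$ large. By Step~2, the right side is within $\eps$ in $L^2$ of
\[
[\bar\zeta_t]_1+O\bar u(\bar\zeta_t)=h^*-\bar g(\bar\zeta_t)/\kappa.\qedhere
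\]
\end{proof}

\subsection{The planted law is close to the GOE}
\begin{proposition}\label{prop:small}
If $\delta$ is small enough in terms of $\mathbf t_0$ and $r$, then $\cB_*\leq2\delta_0$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Fix $\eps\in(0,1)$. The matrices $J$ that occur in the event $E_n$ of \eqref{eq:En} form a set of $\gamma$-measure at least $1/n$. So, for large $n$, we can choose $(J,\ul x)\in E_n$ with two properties. First, $J$ satisfies the conclusion of Proposition~\ref{prop:center} with $c_1=1+6\sqrt k$. Second, by \eqref{eq:U} and Markov's inequality,
\begin{equation}\label{eq:markov}
p^{\otimes n}\big\{\ul{\tilde x}:(J,\ul{\tilde x})\in\mathcal U_n(\mathbf t_0,r)\big\}\leq n^2e^{-n(\cD_*-\delta_0)}.
\end{equation}

\emph{Step 1: a center.} Apply Lemma~\ref{lem:tap} with $\eps/4$. Approximate the components of $w^*$ and the eigenvectors of $\Delta$ by terms, and evaluate these terms at $(J,\ul x)$. This gives a matrix $W^*$ with bounded entries, and a symmetric matrix $\Delta_n$ with entries $O(1/n)$. If the approximation is accurate enough and $n$ is large, then $|\Delta_n|\leq7\sqrt\delta\leq1$, and the empirical law of $W^*$ is within $d_2$-distance $\eps$ of $\law(\bar w)$.

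The empirical law of the rows of $(J+\Delta_n)V^*-H^*$ converges weakly. The limit has $L^2$ norm less than $\|\bar g\|_2/\kappa+\eps/2$. So there is a set $\mathcal I$ of $o(n)$ rows, outside which this matrix has norm at most $\sqrt n(\|\bar g\|_2/\kappa+\eps/2)$. Let $\mathbf 1_{\mathcal I}$ be the coordinate projection, let $\Pi_n$ be the projection on the columns of $V^*$, and set
\[
J'=J+\Delta_n-\mathbf 1_{\mathcal I}J\Pi_n-\Pi_nJ\mathbf 1_{\mathcal I}.
\]
The third term cancels $JV^*$ on $\mathcal I$. The fourth maps vectors with bounded entries to vectors of norm $o(\sqrt n)$. Thus $W^*$ is an $\eps$-center for $J'$. Moreover $\|J'\|\leq10$ and $|J'-J|\leq c_1$. Proposition~\ref{prop:center} and Lemma~\ref{lem:param}(c) give
\begin{equation}\label{eq:many}
e^{n(\cB_*-c\eps)}\leq e^{n(\cD_*+\delta)}\,\mathsf P^{J'}(T_n).
\end{equation}

\emph{Step 2: back to $J$.} Let $\ul y\in T_n$ satisfy $|J'V-H^0|^2\leq\delta n$. We claim that $J$ and the spins of $\ul y$ form an element of $\mathcal U_n(\mathbf t_0,r)$.

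Each query $t_l$ of $\mathbf t_0$ is a linear combination of $v_1,\dots,v_l$, with coefficients that depend only on $\mathbf t_0$. Let $\tilde t_l$ and $\tilde h_l$ be the corresponding combinations of the columns of $V$ and $H^0$. Then $\tilde t_l=\varphi_l(x',\tilde h_1,\dots,\tilde h_{l-1})$ site by site. Write $d_n(a,a')=\frac1n\sum_i(|a_i-a_i'|\wedge1)$. The definition of $J'$ gives
\[
d_n(J\tilde t_l,\tilde h_l)\leq c'\sqrt\delta+o(1),
\]
where $c'$ depends only on $\mathbf t_0$. Let $t_l$ now denote the term evaluated at $J$ and the spins of $\ul y$. Since $\varphi_l$ is bounded and Lipschitz,
\[
d_n(Jt_l,J\tilde t_l)\leq\frac{3|t_l-\tilde t_l|}{\sqrt n}\leq c'\Big(\sum_{j<l}d_n(Jt_j,\tilde h_j)\Big)^{1/2}.
\]
By induction on $l$, all the distances $d_n(Jt_l,\tilde h_l)$ are as small as we wish when $\delta$ is small in terms of $\mathbf t_0$. Since $\ul y\in T_n$, the claim follows for $\delta$ small in terms of $\mathbf t_0$ and $r$.

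By the claim, \eqref{eq:markov} and Lemma~\ref{lem:param}(b), we have $\mathsf P^{J'}(T_n)\leq(n^2+1)e^{-n(\cD_*-\delta_0)}$. With \eqref{eq:many}, this gives $\cB_*\leq\delta+\delta_0+c\eps$. Let $\eps\to0$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{prop:static}]
Let $P$ be the planted law at size $N$, where $N$ now runs through all integers. Let $\mathcal A$ be the event that $\ul y\in T_N$, $|JV-H|\leq\sqrt{\delta N}$ and $|JV-H^0|\leq\sqrt{\delta N}$. By \eqref{eq:Sigma} and Lemma~\ref{lem:param}(a), $P(\mathcal A)\to1$.

We have $f=\mathsf Tv$ and $\sJ f=\mathsf Th^0$ for a matrix $\mathsf T$ with $|\mathsf T|=\|f\|_2$. So $\Phi_N\geq\Phi_\nu-c\sqrt\delta$ on $\mathcal A$ for large $N$. Here and below, $c$ depends only on the model \eqref{eq:Z}.

Under $\mathsf P^J$ the spins have law $p^{\otimes N}$. By Lemma~\ref{lem:param}(c),
\[
Z_N(J)\geq e^{N(\Phi_\nu-c\sqrt\delta)}\,\mathsf P^J(\mathcal A)\geq e^{N(\Phi_\nu-\cD_*-c\sqrt\delta)}\,P(\mathcal A|J)\int e^{\ell(\ul y,J)}\dd\mu^{\otimes N}.
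\]
The last integral is the density of the planted law of $J$, so it is at least $1/N$ with high probability under $P$. By Proposition~\ref{prop:first}, the event $\{\ln Z_N\geq N(\bar\phi-c\sqrt\delta)\}$ therefore has high probability under $P$.

By \eqref{eq:entineq}, \eqref{eq:Kbound} and Proposition~\ref{prop:small}, this event has $\gamma$-measure at least $e^{-3\delta_0N}$ for large $N$. Then \eqref{eq:conc} and \eqref{eq:lip} give
\[
\liminf_{N\to\infty}\phi_N\geq\bar\phi-c\sqrt{\delta_0}.
\]
Since $\delta_0$ is arbitrary, $\phi_N$ converges.
\end{proof}

\end{document}
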